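\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title{A Problem of Ein on Varieties with Small Dual Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer the question left open by Ein in [E]: can a smooth nondegenerate variety $X\subset\PP^N$, other than a hypersurface, satisfy $\dim X^*=\dim X>\frac23N$? It cannot. The classification of smooth varieties with smooth duals therefore no longer depends on Hartshorne's conjecture. We also prove that the dual of a smooth nonlinear variety is a hypersurface whenever $\dim X\ge(\frac34+\varepsilon)N$ and $N$ is large.

\begin{description}
\item \textsl{2020 Mathematics Subject Classification:} 14N05 (14M07; 57R20)
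\item \textsl{Key words and phrases:} Dual varieties; Small codimension; Characteristic classes.
\end{description}
\end{abstract}

\section{Introduction}

Varieties are complex, projective and irreducible. Our references for projective duality are [E] and [T].

Let $X\subsetneq\PP^N$ be a smooth nondegenerate variety of dimension $n$ and codimension $r$. Its dual variety $X^*$ has dimension $N-1-k$, where $k$ is the \textsl{defect} of $X$. By a theorem of Zak, $\dim X^*\ge n$. Our first result determines the case of equality.

\medskip
\textbf{Theorem 1.} \textsl{If $\dim X^*=\dim X$, then $X$ is a hypersurface, the Segre variety $\PP^1\times\PP^{n-1}\subset\PP^{2n-1}$, the Grassmannian $Gr(2,5)\subset\PP^9$, or the spinor variety $S_{10}\subset\PP^{15}$.}
\medskip

Ein [E, Theorem 4.5] proved this when $n\le\frac23N$. The remaining range would be covered by Hartshorne's conjecture on complete intersections [Ha], and it is the range treated here.

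If $X^*$ is smooth, Zak's inequality applies to $X^*$ as well, so that $\dim X^*=n$. A smooth hypersurface of degree $d$ has a dual of degree $d(d-1)^n$. Hence we obtain

\medskip
\textbf{Corollary.} \textsl{The smooth nondegenerate varieties with smooth dual are the quadric hypersurfaces, $\PP^1\times\PP^{n-1}$, $Gr(2,5)$ and $S_{10}$.}
\medskip

The \textsl{duality defect conjecture} (cf. [J], [IR]) predicts, more generally, that $k=0$ whenever $n>2r$. It is known for $r=2$ ([E], [HS]). For $r=3$ it was checked by Oaland for $N\le140$, and proved by Jorgenson [J] for odd $N$, which is the case $r=3$ of Theorem 1. We know of no earlier result that covers all large $N$ for even one $r\ge3$. We prove the conjecture in a range that is linear in $r$.

\medskip
\textbf{Theorem 2.} \textsl{For every $\varepsilon>0$ there is an $n_0$ such that $X^*$ is a hypersurface whenever $n\ge n_0$ and $n\ge(3+\varepsilon)r$.}
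\medskip

This falls short of the full conjecture: the constant is $3+\varepsilon$ instead of $2$, and our $n_0$ is not explicit.

The method comes from Duan's work [D] on isoparametric submanifolds. Duan pins down a characteristic class by splitting the tangent bundle and requiring a part of it to descend to a focal manifold. He then shows that this class violates a congruence on the leaf spheres. Here the conormal variety replaces the isoparametric submanifold, $X$ and $X^*$ replace the focal manifolds, and projective spaces replace the spheres. The description of the defect by a recurrent sequence of Segre numbers is due to Holme [Ho] and is the basis of [HS] and [J]. The congruences are Schwarzenberger's [S], which were used in codimension two in [HS].

\section{Projective manifolds of positive defect}

In Sections 2--4 we assume that $k\ge1$ and $b_2(X)=1$.

Let $E=N_{X/\PP^N}(-1)$. It is a globally generated bundle of rank $r$. The conormal variety
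\[
Z=\{(p,H)\in X\times\PP^{N*}\mid H\text{ is tangent to }X\text{ at }p\}
\]
is the bundle $\pi:\PP(E)\to X$ of one-dimensional quotients of $E$, and its second projection has image $X^*$. Let $x$ and $y$ be the hyperplane classes of $\PP^N$ and $\PP^{N*}$. Pullbacks are denoted by the same letters, and $y$ is the tautological class of $\PP(E)$. The Segre class of a bundle $V$ is $s(V)=1/c(V^\vee)$. We put
\[
\delta_j=\int_Zx^{n-j}y^{r-1+j}=\int_Xs_j(E)\,x^{n-j},\qquad 0\le j\le n .
\]
The following facts will be used.

\medskip
\noindent (2-1) A general fibre of $Z\to X^*$ is a linear space $\PP^k\subset X$ (reflexivity, [T]). Every fibre has dimension at most $r-1$ (Zak's theorem on tangencies, [Z]). In particular $k\le r-1$, with equality exactly when $\dim X^*=n$.

\medskip
\noindent (2-2) $\pi_i(\PP^N,X)=0$ for $i\le n-r+1$, and so $H^{2i}(X;\ZZ)=\ZZ x^i$ for $2i\le n-r$ (Barth and Larsen, [L, \S3.2]). Thus $b_2(X)=1$ is automatic if $n\ge r+2$.

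\medskip
\noindent (2-3) We have $\delta_j>0$ for $j\le n-k$ and $\delta_j=0$ for $j>n-k$. The ratios $u_j=\delta_{j+1}/\delta_j$, $0\le j<n-k$, are nonincreasing. Indeed $\delta_0=\deg X$ and $\delta_{n-k}=\deg X^*$, and the multidegrees of an irreducible subvariety of a product of two projective spaces are log-concave with no internal zeros (Khovanskii and Teissier, cf. [Hu, Theorem 21]).

\medskip
\noindent (2-4) Every Schur polynomial $s_\lambda$ with $|\lambda|\le n$ satisfies $\int_Xs_\lambda(E)x^{n-|\lambda|}\ge0$, because $E$ is globally generated [Fu, Example 12.1.7].

\medskip
If $c_1(E),\dots,c_j(E)$ are multiples of powers of $x$, we write
\[
c_j(E)=a_jx^j,\qquad s_j(E)=s_jx^j,\qquad \ch_j(E)=p_jx^j/j!,\qquad m=a_1 .
\]
Then $s_j=\delta_j/\delta_0$, and $\sum s_jt^j=\exp(\sum p_jt^j/j)$ in the degrees where these numbers are defined. If all the Chern classes of $E$ are such multiples, we define the \textsl{Chern roots} $z_1,\dots,z_r\in\mathbb{C}$ by
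\[
q(t)=\sum_i(-1)^ia_it^i=\prod_i(1-z_it).
\]
In that case $p_j=\sum z_i^j$, and

\medskip
\noindent (2-5)\qquad $q(t)\sum_{j\le n}s_jt^j\equiv1\pmod{t^{n+1}}$.
\medskip

Let $Z\xrightarrow{\psi}Y\to X^*$ be the Stein factorization. The class $y$ is ample on $Y$. Let $Y^\circ\subset Y$ be the open set over which the fibres of $\psi$ have dimension $k$, and put $Z^\circ=\psi^{-1}(Y^\circ)$.

\medskip
\textbf{Lemma 1.} \textsl{(1) $Y\setminus Y^\circ$ has codimension at least $3$, and $Z\setminus Z^\circ$ has codimension at least $2$.}

\textsl{(2) $Y^\circ$ is smooth, and $Z^\circ=\PP(F)$ with tautological class $x$, for a bundle $F$ of rank $k+1$ on $Y^\circ$.}

\textbf{Proof.} Put $\ell=\dim Y$, so that $\int_Zx^ky^\ell>0$. Suppose that a prime divisor $D\subset Z$ has an image of codimension at least $2$ in $Y$. Its class is $ax+by$ for some $a,b$. From $D\cdot x^{k-1}y^\ell=0$ we get $a=0$, and then from $D\cdot x^ky^{\ell-1}=0$ we get $b=0$. This is impossible.

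The fibres over $Y\setminus Y^\circ$ have dimension at least $k+1$. A component of this set cannot have codimension $1$, since $Z$ is irreducible. It cannot have codimension $2$, since its preimage would then contain a divisor as above. This proves (1).

Statement (2) is Fujita's lemma ([Fj, Lemma 2.12], cf. [AD, Proposition 4.10]). It says that an equidimensional projective morphism from a manifold onto a normal variety is a projective bundle, if a relatively ample line bundle restricts on the general fibre to $(\PP^k,\OO(1))$. $\square$

\section{The cohomology of the fibrations $X\leftarrow Z\to Y$}

The tangent bundle of $Z^\circ$ splits in two ways, once for each fibration. The relative Euler sequences turn this into the identity

\medskip
\noindent (3-1)\qquad $\ch TX+\ch(E^\vee)\,e^y=\ch TY^\circ+\ch(F^\vee)\,e^x$\quad in $H^*(Z^\circ;\QQ)$.
\medskip

\noindent The normal sequence of $X$ gives

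\medskip
\noindent (3-2)\qquad $\ch TX=(N+1-\ch E)\,e^x-1$.
\medskip

\noindent The point of (3-1) is that $\ch TY^\circ$ and $\ch F^\vee$ come from the base of $\psi$.

\medskip
\textbf{Lemma 2.} \textsl{We have $2m=n-k$, $c_1(F)=my$ and $c_1(Y^\circ)=(r+m)y$.}

\textbf{Proof.} By Lemma 1, the classes $x,y$ form a basis of $H^2(Z^\circ;\QQ)$. As $c_1(F)$ vanishes on the fibres of $\psi$, it equals $m'y$ for some $m'$. The part of degree one in (3-1) reads
\[
(n+1-2m)x+ry=c_1(Y^\circ)-m'y+(k+1)x .
\]
Restricting to a fibre of $\psi$ gives $2m=n-k$, and then $c_1(Y^\circ)=(r+m')y$. In degree two the class $\ch_2(E)$ cancels from the left side, and we are left with

\medskip
\noindent (3-3)\qquad $\frac{k+1}2x^2-mxy+\frac r2y^2=\ch_2(Y^\circ)+\frac{k+1}2x^2-m'xy+\ch_2(F)$.
\medskip

\noindent So $(m'-m)xy$ comes from $Y^\circ$. Since $k\ge1$, the Leray--Hirsch theorem for $\psi$ forces $m'=m$. $\square$

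\medskip
\textbf{Remark 1.} The first formula of Lemma 2 is due to Ein [E] and contains Landman's parity theorem. The restriction of (3-1) to a fibre of $\psi$ reflects Ein's self-duality of the normal bundle of a contact locus. What we gain below comes from the terms that involve both $x$ and $y$. $\square$

\medskip
\textbf{Lemma 3.} \textsl{Suppose that $k=r-1$. Then $Y^\circ=Y$, and for $j\le m-1$}
\[
H^{2j}(X;\QQ)=\QQ x^j,\qquad H^{2j}(Y;\QQ)=\QQ y^j .
\]
\textsl{Writing $s_j(F)=s_j'y^j$ for these $j$, we have $s_j'=\delta_{2m-j}/\delta_{2m}$.}

\textbf{Proof.} All fibres of $\psi$ have dimension $k$, by (2-1). So $Z$ is a $\PP^{r-1}$-bundle over both $X$ and $Y$, and these two manifolds have the same Betti numbers. Since $n-r=2m-1$, the statement on cohomology follows from (2-2). Finally,
\[
\delta_{2m-j}=\int_Zx^{r-1+j}y^{n-j}=\int_Ys_j(F)\,y^{n-j}.\qquad\square
\]

\section{Computation in the Chern classes}

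We begin with the case $k=r-1$ of Theorem 1.

\medskip
\textbf{Lemma 4.} \textsl{If $k=r-1$, then $m<r$, and $s_j=s_j'=\binom mj$ for $j\le m-2$.}

\textbf{Proof.} Suppose that $m\ge r$. By Lemma 3 the classes $c_i(E)$ with $i\le r-1$ are multiples of $x^i$. So is $c_r(E)$, by the self-intersection formula $c_r(N_{X/\PP^N})=(\deg X)x^r$. The Chern roots are therefore defined.

By (2-3), the sum in (2-5) has degree $2m=n+1-r$. The product in (2-5) is thus a nonconstant polynomial of degree at most $n+1$, and it must be $1-\lambda t^{n+1}$ with $\lambda\ne0$. Consequently $a_r\neq0$, and the $z_i$ are distinct numbers with a common absolute value $\rho>0$.

On $Z=\PP(E)$ we have $\sum(-1)^ia_ix^iy^{r-i}=0$. After division by $(-1)^ra_r$, this is a monic relation of degree $r$ for $x$ over $H^*(Y;\QQ)$. It is therefore the relation that defines the Chern classes of $F$, and $c_1(F)=(a_{r-1}/a_r)y$. By Lemma 2,
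\[
m=\frac{a_{r-1}}{a_r}=\sum_i\frac1{z_i}=\frac1{\rho^2}\sum_i\bar z_i=\frac m{\rho^2}.
\]
So $\rho=1$. As $r\ge2$ and the $z_i$ are distinct, $m=\sum z_i<r$. This contradiction proves that $m<r$.

Now let $2\le d\le m-1$. By Lemma 3, the part of degree $d$ in (3-1) is a relation among the monomials $x^{d-i}y^i$. These are linearly independent, since $d<r$. Write $\ch_j(F)=p_j'y^j/j!$. The coefficients of $x^{d-1}y$ and of $xy^{d-1}$ give
\[
(-1)^{d-1}p_{d-1}=-m,\qquad(-1)^{d-1}p'_{d-1}=-m .
\]
Hence $p_j=p_j'=(-1)^{j-1}m$ for $1\le j\le m-2$. In these degrees both Segre series agree with $(1+t)^m$. $\square$

\medskip
Only three possibilities survive beyond Ein's range.

\medskip
\textbf{Lemma 5.} \textsl{If $k=r-1$ and $n>2r$, then one of the following holds.}

\textsl{(a) $m=5$, $r\ge6$ and $(s_1,s_2,s_3,s_4)=(5,10,10,10)$.}

\textsl{(b) $m=4$, $r\ge5$ and $(s_1',s_2',s_3')=(4,6,9)$.}

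\textsl{(c) $m=3$, $r=4$ and $n=9$.}

\textbf{Proof.} We have $2m=n-r+1\ge r+2$, and $r\ge m+1$ by Lemma 4. So $m\ge3$, and $m=3$ leads to (c). Lemmas 3 and 4 give
\[
u_{m-3}=\frac{s_{m-2}}{s_{m-3}}=\frac3{m-2},\qquad u_{m+2}=\frac{s'_{m-3}}{s'_{m-2}}=\frac{m-2}3 .
\]
By (2-3) the first number is at least the second, so $m\le5$.

If $m=5$, then $u_2=u_7=1$. Hence $u_3=1$ and $s_4=s_3=10$.

Let $m=4$, so that $k\ge4$. Restrict the part of degree three in (3-1) to a fibre of $\psi$. By (3-2) we get
\[
n+1-3m-3p_2-2p_3=k+1 .
\]
With $p_2=-4$ this gives $p_3=4$, and then $s_3=4$. Thus $u_2=\frac23=u_6$. Hence $s_2'/s_3'=u_5=\frac23$, and $s_3'=9$. $\square$

\medskip
We turn to an arbitrary defect $k\ge1$, as needed for Theorem 2.

\medskip
\textbf{Lemma 6.} \textsl{If $n-r\ge6$ and $m\ge4$, then}
\[
|p_2|\le m^2\qquad\text{\textsl{and}}\qquad|2p_3+3p_2+m+6|\le9(m+2).
\]

\textbf{Proof.} The numbers $p_2$ and $p_3$ are defined, by (2-2). The first inequality follows from $p_2=s_2-a_2$, $m^2=s_2+a_2$ and (2-4).

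Cut $X$ by $k-1$ general hyperplanes. The section has dimension $2m+1$, and it has $b_2=1$ by the Lefschetz theorem. Its bundle $E$ is the restriction of that of $X$. So it has the same $m$, $p_2$, $p_3$ and the same $\delta_j$ for $j\le2m+1$. By (2-3) its defect is $1$. We may therefore assume that $k=1$ and $n=2m+1$. Then $\dim Y=N-2$, and Lemma 2 gives
\[
\ch(F^\vee)\,e^x=1+e^{2x-my}.
\]

Let $T\subset Y$ be the intersection of $N-4$ general hyperplanes, pulled back from $X^*$. By Lemma 1 and Bertini's theorem, $T$ is a smooth connected projective surface inside $Y^\circ$. By Lemma 2 and adjunction, $K_T=(m-3)y$, which is ample.

We evaluate classes on $T$ and on the threefold $\psi^{-1}(T)$, and divide all values by $\int_Ty^2$. On the threefold,
\[
y^3=0,\qquad xy^2=1,\qquad x^2y=m,\qquad x^3=\sigma
\]
for some number $\sigma$. Equation (3-3) can be written as
\[
2x^2-2mxy+ry^2=2\ch_2(Y^\circ)+(2x-my)^2 .
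\]
Multiplying by $x$, we find that $2\ch_2(Y^\circ)=m^2+r-2\sigma$ on $T$. The normal bundle of $T$ contributes $N-4=2m+r-3$. Hence
\[
K_T^2-2c_2(T)=m^2-2m+3-2\sigma,\qquad\text{that is,}\qquad c_2(T)=\sigma-2m+3 .
\]
The Bogomolov--Miyaoka--Yau inequality $K_T^2\le3c_2(T)$ [BHPV, Chapter VII] now says that $\sigma\ge m^2/3$.

Finally we take the part of degree three in (3-1). The class $\ch_3(Y^\circ)$ vanishes on $T$, so that
\[
(2-m-3p_2-2p_3)\sigma+3mp_2-3m=(2x-my)^3=8\sigma-6m^2 .
\]
This is the same as
\[
(2p_3+3p_2+m+6)\,\sigma=3m(p_2+2m-1).
\]
The bounds for $\sigma$ and $p_2$ give the second inequality. $\square$

\medskip
If $n\ge3r$, the Chern roots are defined by (2-2). Their sum $m$ lies between $n/3$ and $n/2$, by Lemma 2 and (2-1). We show that each single root is small in comparison.

\medskip
\textbf{Lemma 7.} \textsl{Along any sequence of varieties with $k\ge1$, $n\ge3r$ and $n\to\infty$, we have $\max_i|z_i|=o(n)$.}

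\textbf{Proof.} By (2-4), $s_\lambda(z_1,\dots,z_r)\ge0$ for $|\lambda|\le n$. The power $m^j=(\sum z_i)^j$ is a positive integral combination of all the $s_\lambda$ with $|\lambda|=j$. Therefore
\[
0\le a_j\le m^j,\qquad0\le s_j\le m^j\qquad(j\le n).
\]

Take a subsequence along which $s_j/m^j$ tends to a limit $\tau_j$ for every $j$. A minor of the Toeplitz matrix $(s_{j-i})$ is a skew Schur polynomial in the roots, so any fixed minor is nonnegative for large $n$. Thus all minors of $(\tau_{j-i})$ are nonnegative, and $\tau_0=\tau_1=1$. By the theorem of Aissen, Schoenberg, Whitney and Edrei ([ASW], [Ed]), such a sequence satisfies
\[
\sum_j\tau_jt^j=e^{\gamma t}\prod_i\frac{1+\beta_it}{1-\alpha_it},\qquad\alpha_i,\beta_i,\gamma\ge0,\quad\sum_i(\alpha_i+\beta_i)<\infty .
\]
Comparing the coefficients of $t^3$ in the logarithms, and using Lemma 6, we get
\[
\sum_i(\alpha_i^3+\beta_i^3)=\lim p_3/m^3=0 .
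\]
So the series is $e^t$. It follows that $s_j/m^j\to1/j!$ along the whole sequence, and that $u_j/m\to1/(j+1)$ for each fixed $j$.

Let $0<\theta<1$, and fix $j_0$ with $1/(j_0+1)<\theta$. For large $n$ we have $u_{j_0}\le\theta m$. By (2-3) this implies
\[
s_j\le\theta^{\,j-j_0}m^j\qquad(j_0\le j\le n).
\]
Suppose that a Chern root $z$ has $|z|\ge\theta^{1/3}m$. The product in (2-5) vanishes at $t=1/z$, so
\[
1\le\sum a_is_j|z|^{-i-j},
\]
where the sum is over $i\le r$ and $j\le n$ with $i+j>n$. There are at most $r^2$ terms, and in each of them $j\ge2n/3$ and $i+j\le4n/3$. Each term is thus at most
\[
\theta^{\,2n/3-j_0}\,\theta^{-4n/9}=\theta^{\,2n/9-j_0}.
\]
This is impossible for large $n$. Since $\theta$ was arbitrary, the lemma follows. $\square$

\section{A topological constraint on projective manifolds of small codimension}

Both theorems are obtained by testing the computations of Section 4 against the following form of Schwarzenberger's conditions [S].

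\medskip
\textbf{Lemma 8.} \textsl{Let $V$ be a topological complex vector bundle of rank $v$ on $\PP^J$, and let $h$ be the hyperplane class.}

\textsl{(1) If $c(V)=\prod_{i=1}^v(1+z_ih)$ with $z_i\in\mathbb{C}$, then $\sum_i\binom{z_i+b}j\in\ZZ$ for all $b\in\ZZ$ and $0\le j\le J$.}

\textsl{(2) Write $s(V)=\sum s_jh^j$. If $m$ is an integer and $s_j=\binom mj$ for all $j<J$, then $s_J\equiv\binom mJ$ mod $(J-1)!$.}

\bigskip
\textbf{Proof of Theorem 1.} By Ein's theorem it is enough to exclude the case $r\ge2$, $k=r-1$, $n>2r$. Here $b_2(X)=1$ by (2-2), so Lemma 5 applies.

In case (a), restrict $E$ to a linear $\PP^4$ in a fibre of $\psi$. Lemma 8(2) gives $10\equiv\binom54$ mod $6$, which is false.

In case (b), restrict $F$ to a linear $\PP^3$ in a fibre of $\pi$. Lemma 8(2) gives $9\equiv\binom43$ mod $2$, which is false.

In case (c), we have $N=13$ and $-K_X=7x$ by (3-2). The intersection $S$ of $X$ with seven general hyperplanes is a K3 surface of degree $d=\deg X$. Zak's theorem on linear normality [Z] says that $X$ is linearly normal if $3n>2(N-1)$, and this holds here. So $h^0(\OO_X(1))=14$. All the intermediate sections have $H^1(\OO)=0$, and therefore $h^0(\OO_S(1))=7$. By Riemann--Roch on $S$ we have $7=d/2+2$, so $d=10$.

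On the other hand, (3-2) applied to $S$ gives $2\ch_2(S)=-(3+p_2)x^2$, where $p_2=2s_2-9$. Hence
\[
24=c_2(S)=10\,(s_2-3).
\]
This is false, because $s_2$ is an integer by (2-2). $\square$

\bigskip
\textbf{Proof of Theorem 2.} Suppose that the theorem fails for some $\varepsilon$. Then there is a sequence of varieties with $k\ge1$, $n\ge(3+\varepsilon)r$ and $n\to\infty$. By Lemma 7 there are positive integers $R=o(n)$ with $|z_i|\le R$ for all $i$.

Put $J=\lfloor(n-r)/2\rfloor$. By (2-2), the linear inclusion $\PP^J\to\PP^N$ is homotopic to a continuous map into $X$. Applying Lemma 8(1) to the pullback of $E$, we get

\medskip
\noindent (5-1)\qquad $\sum_{i=1}^r\binom{z_i+b}j\in\ZZ$\quad for $b\in\ZZ$ and $0\le j\le J$.
\medskip

Let $j_1=J-r+1$ and $b=\lfloor j_1/2\rfloor$. Then
\[
j_1\ge\frac{n-3r}2\ge\frac{\varepsilon n}{2(3+\varepsilon)} .
\]
For $j_1\le j\le J$ and $|z|\le R$ we have
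\[
\left|\binom{z+b}j\right|\le\frac1{j!}\prod_{l=1}^b(R+l)\prod_{l=1}^{j-b}(R+l)\le\binom{R+n}R^2\binom jb^{-1}\le e^{o(n)}\,2^{-b}.
\]
For large $n$ this is less than $1/r$. So the integers (5-1) vanish for the $r$ consecutive values $j=j_1,\dots,J$.

The polynomials $\binom{z+b}j$ with these $j$ span the space of all products $\binom{z+b}{j_1}g(z)$ with $\deg g<r$. Hence
\[
\sum_i\binom{z_i+b}{j_1}g(z_i)=0\qquad\text{whenever }\deg g<r .
\]
Given a root $z_i$, choose $g$ to vanish at the roots different from $z_i$, but not at $z_i$. We get $\binom{z_i+b}{j_1}=0$. Every Chern root is therefore an integer.

The polynomial $\prod(1+z_it)$ has nonnegative coefficients, so no $z_i$ is negative. Their sum $m$ is positive. Thus $s_n$, which is the sum of all monomials of degree $n$ in the $z_i$, is positive. By (2-3) this means that $k=0$, a contradiction. $\square$

\bigskip
\textbf{Proof of Lemma 8.} The Chern character identifies $K(\PP^J)$ with $\ZZ[\xi]/(\xi^{J+1})$, where $\xi=e^h-1$. For (1), note that
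\[
\ch(V\otimes\OO(b))=\sum_i(1+\xi)^{z_i+b}=\sum_j\xi^j\sum_i\binom{z_i+b}j .
\]

For (2), write $\ch V=v+\sum p_jh^j/j!$. The hypothesis says that $p_j=(-1)^{j-1}m$ for $1\le j<J$. The class $V+m\OO(-1)-(v+m)$ then has Chern character
\[
\frac{p_J-(-1)^{J-1}m}{J!}\,\xi^J .
\]
So $p_J-(-1)^{J-1}m$ is divisible by $J!$. By Newton's formula this number equals $J\left(s_J-\binom mJ\right)$, and (2) follows. $\square$

\medskip
\textbf{Remark 2.} The constant $3$ in Theorem 2 is the limit of our argument. For $2r<n<3r$, statement (2-2) does not reach all the Chern classes of $E$, and (5-1) supplies fewer conditions than there are roots. Theorem 1 avoids this difficulty because, when $k=r-1$, the second fibration is a projective bundle over the whole of $Y$. $\square$

\begin{center}
\textbf{References}
\end{center}

[AD] C. Araujo and S. Druel, On codimension 1 del Pezzo foliations on varieties with mild singularities, Math. Ann. 360 (2014), 769--798.

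[ASW] M. Aissen, I. J. Schoenberg and A. M. Whitney, On the generating functions of totally positive sequences I, J. Analyse Math. 2 (1952), 93--103.

[BHPV] W. Barth, K. Hulek, C. Peters and A. Van de Ven, Compact complex surfaces, 2nd ed., Springer, 2004.

[D] H. Duan, A problem of Hsiang--Palais--Terng on isoparametric submanifolds, arXiv preprint, December 2003.

[E] L. Ein, Varieties with small dual varieties I, Invent. Math. 86 (1986), 63--74.

[Ed] A. Edrei, On the generating functions of totally positive sequences II, J. Analyse Math. 2 (1952), 104--109.

[Fj] T. Fujita, On polarized manifolds whose adjoint bundles are not semipositive, Algebraic geometry (Sendai, 1985), Adv. Stud. Pure Math. 10 (1987), 167--178.

[Fu] W. Fulton, Intersection theory, 2nd ed., Springer, 1998.

[Ha] R. Hartshorne, Varieties of small codimension in projective space, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

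[Ho] A. Holme, The geometric and numerical properties of duality in projective algebraic geometry, Manuscripta Math. 61 (1988), 145--162.

[HS] A. Holme and M. Schneider, A computer aided approach to codimension 2 subvarieties of $\PP_n$, $n\ge6$, J. reine angew. Math. 357 (1985), 205--220.

[Hu] J. Huh, Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs, J. Amer. Math. Soc. 25 (2012), 907--927.

[IR] P. Ionescu and F. Russo, On dual defective manifolds, Math. Res. Lett. 21 (2014), 1137--1154.

[J] G. Jorgenson, Linear recurrence sequences and the duality defect conjecture, arXiv preprint, 2018.

[L] R. Lazarsfeld, Positivity in algebraic geometry I, Springer, 2004.

[S] R. L. E. Schwarzenberger, Appendix One to F. Hirzebruch, Topological methods in algebraic geometry, 3rd ed., Springer, 1966.

[T] E. Tevelev, Projective duality and homogeneous spaces, Encyclopaedia Math. Sci. 133, Springer, 2005.

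[Z] F. L. Zak, Tangents and secants of algebraic varieties, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{document}
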